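\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The number of moduli of Jacobians with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

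\begin{abstract}
We prove that a family of complex curves of genus $g$ whose Jacobians have real multiplication by a field of degree $g$ has at most three moduli, whatever the genus. This is attained whenever $2g+1\geq 7$ is prime. The same bound holds for multiplication by any number field whose signatures are all of the form $(n,0)$ or $(n,1)$. The main step is a formula which determines the sign of the third Chern character of the Hodge bundle for families of curves of compact type.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the intersection of the Torelli locus with Hilbert modular varieties. An abelian variety of dimension $g$ has \emph{real multiplication} if its endomorphism algebra contains a totally real field of degree $g$. The basic problem is the following.

\begin{question}\label{question}
How large can the dimension of a subvariety of $\cM_g$ be, if all the Jacobians which it parametrizes have real multiplication?
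\end{question}

Here $\cM_g$ is the moduli space of smooth complex curves of genus $g\geq2$. We write $\cT_g^\circ$ for its image in the Siegel modular variety $\cA_g$, and $\cT_g$ for the closure of this image. A Hilbert modular variety in $\cA_g$ has dimension $g$, so a count of parameters predicts that it misses $\cT_g^\circ$ once $g\geq7$. Van der Geer and Oort \cite{GO} expected excess intersections nevertheless, and these do occur. For every prime $p\geq 7$ there are families of curves of genus $(p-1)/2$ with real multiplication depending on two parameters (Mestre \cite{Me}), and even on three (Ellenberg \cite{El}).

Previous upper bounds grow with the genus. Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT} studied the number of moduli of Jacobians with some non-trivial endomorphism. Building on work of Hain \cite{Ha}, de Jong and Zhang \cite{JZ} showed that for $g\geq5$ a Hilbert modular variety is not generically contained in $\cT_g^\circ$, and Bainbridge and M\"oller \cite{BM} completed the case $g=4$. This gives the bound $g-1$ in Question \ref{question} for $g\geq4$, which is the best one known to us. The recent preprint \cite{Ch} on the Coleman--Oort conjecture excludes special subvarieties for $g\geq1000$, but a component of the intersection considered here need not be special.

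We show that the answer is three, and that it applies to a wider class of endomorphisms. Let a number field $F$ act up to isogeny on an abelian variety $A$, defined over an algebraically closed extension of $\C$. For an embedding $\sigma:F\to\C$, let $n_\sigma$ be the dimension of the $\sigma$-eigenspace in $H^0(A,\Omega^1_A)$.

\begin{theorem}\label{main}
Let $Y\subseteq\cT_g$ be an irreducible closed subvariety meeting $\cT_g^\circ$. Suppose that the Jacobian at the geometric generic point of $Y$ is isogenous to $A\times A_0$, where $A_0$ is defined over $\C$ (possibly zero), and where a number field $F$ acts on $A$ up to isogeny with
\begin{equation}\label{signature}
\min(n_\sigma,n_{\bar\sigma})\leq1\qquad\text{for all }\sigma:F\to\C .
\end{equation}
Then $\dim Y\leq3$. If $Y$ is complete, as is the case when some $n_\sigma$ vanishes, then $\dim Y\leq 2$.
\end{theorem}

Condition \eqref{signature} is automatic for fields of large degree. Together with Ellenberg's families this gives:

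\begin{corollary}\label{cor}
Let $Y\subseteq\cM_g$ be an irreducible subvariety. If all the Jacobians parametrized by $Y$ have real multiplication, or more generally multiplication by a field of degree $>g/2$, then $\dim Y\leq3$. Equality occurs, with real multiplication, for every $g\geq3$ such that $2g+1$ is prime.
\end{corollary}

A counterexample to Theorem \ref{main} would contain a complete threefold. Over a cover of this threefold there is a family of curves of compact type, and we compute the third Chern character of its Hodge bundle $E$ in two ways:
\begin{itemize}
\item the decomposition of $E$ under $F$ gives $\ch_3(E)\geq0$;
\item the geometry of the curves gives $-720\ch_3(E)\geq M^4$, where $M$ is the moving part of the relative canonical system, and in our situation $M^4>0$.
\end{itemize}
If all fibres are smooth, the inequality in the second item is immediate from Mumford's formula \cite{Mu}. In general that formula contains boundary terms of both signs, and most of the work goes into rewriting it as a sum of non-negative terms (Theorem \ref{cubic}).

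Tautological classes have been used to bound complete subvarieties by Looijenga \cite{Lo} and van der Geer \cite{vdG}. Over a one-dimensional base, comparing the moving part with subbundles of $E$ is Xiao's method \cite{Xi}, which was applied to Shimura curves in \cite{CLZ}.

Section 2 collects what we need about degenerations, Hodge bundles and nodal curves. In Section 3 we prove the formula for $\ch_3(E)$ and Theorem \ref{main}. Section 4 recalls the extremal families and deduces Corollary \ref{cor}.

\subsection*{Notations}
Varieties are defined over $\C$, and actions of fields are unital. An \emph{alteration} is a proper, surjective, generically finite morphism. Line bundles, Cartier divisors and their first Chern classes are denoted by the same letter, and a class of top degree is identified with its degree.

\section{Preliminaries on endomorphisms and Hodge bundles}

Fix $Y$ as in Theorem \ref{main}. Choose an alteration $U\to Y$, with $U$ normal, which carries the corresponding principally polarized abelian scheme $\cJ$, and over whose function field the isogeny and the action of $F$ are defined. Homomorphisms of abelian schemes over a normal base extend from the generic point \cite[I.2.7]{FC}. Hence $\cJ$ is isogenous to $\cB\times A_0$, where $F$ acts up to isogeny on the abelian scheme $\cB\to U$ with multiplicities $n_\sigma$.

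\subsection{Degenerations}

Let $Y^*$ be the closure of $Y$ in the Satake compactification $\cA_g^*$.

\begin{lemma}\label{boundary}
The set $Y^*\setminus Y$ is finite. It is empty if some $n_\sigma$ vanishes.
\end{lemma}

\begin{proof}
A point of $Y^*\setminus Y$ is the limit along a curve in $U$. It is represented by the abelian part of the semi-stable reduction of $\cJ$ along this curve, and the toric part of the reduction is non-zero \cite[V.2.3]{FC}. The abelian part is isogenous to $B\times A_0$, where $B$ is the abelian part of the reduction of $\cB$.

The rational character group of the toric part of the reduction of $\cB$ is an $F$-vector space of dimension $r\geq1$. So $F$ acts on $B$ with multiplicities $n_\sigma-r$. This is impossible if some $n_\sigma$ vanishes. In any case \eqref{signature} shows that each eigenspace of $F$ in $H^1(B,\C)$ is purely of type $(1,0)$ or purely of type $(0,1)$. The rational Hodge structure of $B$ is thus determined by its dimension and a set of embeddings of $F$. It follows that $B\times A_0$ lies in one of finitely many isogeny classes. The algebraic set $Y^*\setminus Y$ is therefore countable, hence finite.
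\end{proof}

\subsection{Decomposition of the Hodge bundle}

Recall that the Hodge bundle of a polarized abelian scheme over a projective variety is nef \cite{Gr}.

\begin{lemma}\label{hodge}
Let $T$ be a smooth projective threefold with a morphism to $U$, and let $E$ be the Hodge bundle of $\cJ\times_UT$. Then $\ch_3(E)\geq0$. Moreover, in real cohomology $c_1(E)$ is a sum of at most $[F:\Q]$ classes of line subbundles of $E$.
\end{lemma}

\begin{proof}
We have $E=E_0\oplus\bigoplus_\sigma E_\sigma$, where $E_0$ is trivial and $E_\sigma$ is nef of rank $n_\sigma$. The $\sigma$-eigenspace in the first cohomology of $\cB\times_U T$ is a flat bundle, and as a $C^\infty$ bundle it is $E_\sigma\oplus\overline{E_{\bar\sigma}}$. Therefore $\ch_j(E_\sigma)=\ch_j(E_{\bar\sigma})$ for odd $j$.

Put $\ell_\sigma=c_1(E_\sigma)=c_1(E_{\bar\sigma})$. One of $E_\sigma$ and $E_{\bar\sigma}$ has rank at most one. So $\ell_\sigma$ is either zero or the class of a line subbundle of $E$, and $\ch_3(E_\sigma)=\ell_\sigma^3/6\geq0$. Now sum over $\sigma$.
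\end{proof}

\subsection{Families of nodal curves}

By a \emph{nodal family} we mean a flat projective morphism $f:X\to T$ onto a smooth projective variety, whose fibres are connected curves with at most nodes and whose general fibre is smooth. Let $\omega$ be its relative dualizing sheaf. Near a node, $X$ has an analytic equation $xy=t$ with $t$ a non-zero function on $T$. The \emph{scheme of nodes} $N\subset X$ is given there by $x=y=0$. It is regularly embedded of codimension two, and it is locally isomorphic to the Cartier divisor $\{t=0\}\subset T$.

An \emph{orientation} of $f$ is a choice, locally constant along $N$, of one branch at each node. We call it the \emph{lower} branch and the other one the \emph{upper} branch. We always take $x$ to be the coordinate on the lower branch. Let $\psi^-$ and $\psi^+$ be the cotangent line bundles of the lower and upper branches along $N$. Then $\omega|_N$ is trivial, and the normal bundle of $N\to T$ is $-\psi^--\psi^+$. If the fibres are trees of smooth curves and $C$ is a component of a fibre, we write $l(C)$ and $u(C)$ for the numbers of nodes at which $C$ is the lower and the upper branch respectively.

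Since $\Omega^1_{X/T}=\omega\otimes I_N$, the Riemann--Roch theorem for local complete intersection morphisms \cite[18.3]{Fu} reads
\begin{equation}\label{grr}
\ch(Rf_*L)=f_*\big(e^L\td(f)\big),\qquad
\td(f)=1-\frac{\omega}{2}+\frac{\omega^2+[N]}{12}+(\text{terms of degree}\geq4).
\end{equation}
Working out the term of degree four gives Mumford's formula for $E=f_*\omega$ (see \cite[\S5]{Mu}, and \cite{FaP} for curves which are not stable). For $\dim T=3$ it says
\begin{equation}\label{mumford}
-720\ch_3(E)=\omega^4+\big((\psi^-)^2-\psi^-\psi^++(\psi^+)^2\big)\cdot[N].
\end{equation}
We shall also use that $\omega$ is nef when the fibres are stable \cite[Ch.~XIV]{ACG}.

\section{Exclusion of complete threefolds}

We prove Theorem \ref{main} by contradiction. Suppose that $\dim Y\geq4$, or that $Y$ is complete of dimension at least three. Intersect $Y^*$ with $\dim Y-3$ general hyperplanes. By Lemma \ref{boundary} we obtain a complete irreducible threefold $Y'\subseteq Y$ which meets $\cT_g^\circ$.

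\subsection{Set-ups}\label{setup}

The Torelli map extends to $\overline{\cM}_g\to\cA_g^*$, and the preimage of $\cA_g$ consists of the curves of compact type, that is, of trees of smooth curves. Hence there is an alteration $T\to Y'$ factoring through $U$, with $T$ smooth and projective, which carries a family of stable curves of compact type with Jacobian $\cJ\times_UT$. Let $E$ be its Hodge bundle.

The smooth fibres map to the bundle $\PP(E)$ of rank one quotients by their canonical systems. The stack of stable maps is proper \cite{FuP}. So after a further alteration these maps extend to a family of stable maps
\[
\phi:X\longrightarrow\PP(E),\qquad f:X\longrightarrow T .
\]
The fibres of $f$ are again trees of smooth curves, and $f_*\omega=E$. After an \'etale cover and a blow-up, we may assume that the $3$-torsion of the Jacobian is constant over $T$, and that $f$ is smooth outside a simple normal crossing divisor $D\subset T$.

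Put $M=\phi^*\cO(1)$. It is a quotient of $f^*E$, hence nef. The evaluation map $f^*E\to\omega$ factors through $M$, since it does so on a dense open subset of the integral scheme $X$. Thus
\[
\omega=M+Z,
\]
where $Z$, the zero scheme of the evaluation map, is an effective Cartier divisor supported on $f^{-1}(D)$.

We first determine $Z$. The argument uses the leading terms of a degenerating differential, as in the theory of twisted differentials \cite{BCGGM}.

\begin{lemma}\label{slopes}
The divisor $Z$ contains no component of positive genus of any fibre. There is a unique orientation of $f$ such that, near each node,
\[
Z=\dv(x)+f^*a
\]
for a germ $a$ of a divisor on $T$ supported on $D$.
\end{lemma}

\begin{proof}
The fibre of $E$ at a point of $T$ is the sum of the spaces $H^0(C,K_C)$ over the components $C$ of the corresponding curve. This gives the first assertion.

At a node we may take $t$ to be a monomial in local equations of $D$. Then $X$ is locally toric with boundary $f^{-1}(D)$, and the Cartier divisor $Z$ is defined by a monomial. After exchanging $x$ and $y$ if necessary, $Z=k\dv(x)+f^*a$ with $k\geq0$. We must show that $k=1$; uniqueness and local constancy of the orientation are then clear.

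The integer $k$ does not change when we restrict to a disc, with parameter $s$, which passes through the given point of $T$ and meets $D$ only there. So we work over such a disc. Give a node $xy=s^m$ the length $m$. For a component $C$ of the central fibre, let $d(C)$ be the multiplicity of $Z$ along $C$. Let $h(C)$ be the distance in the dual tree from $C$ to the nearest component of positive genus.

If $k=0$ at some node, then a section of $E$ generating $M$ there has the form $s^d\cdot(\text{unit})\cdot dx/x$. Its integral over the vanishing cycle is non-zero for small $s\neq0$. This is absurd, because the cycle is separating. So $k\geq1$ at every node, which distinguishes a lower branch $C^-$ and an upper branch $C^+$, and
\begin{equation}\label{jump}
d(C^+)=d(C^-)+km .
\end{equation}
We claim that $d=h$. Since $|h(C^+)-h(C^-)|\leq m$, this will give $k=1$. Both functions vanish on components of positive genus, so let $C$ be rational.

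For a suitable section $\alpha$ of $E$, the restriction of $s^{-d(C)}\alpha$ to $C$ is a non-zero meromorphic form. It must have a pole, and poles can occur only at nodes where $C$ is the upper branch. So from every rational component one can step down to a neighbour, and after finitely many steps one reaches a component of positive genus. By \eqref{jump}, $d(C)\geq h(C)$.

For the converse, let $C_0$ be a component of positive genus nearest to $C$, and let $q\in C_0$ be the node leading to $C$. Symplectic bases for the homology of the components give one for the nearby fibres, and the periods over its $a$-cycles trivialize $E$. Choose a section $\alpha$ of $E$ whose $a$-periods outside $C_0$ vanish identically, and whose restriction to $C_0$ is a holomorphic form which is non-zero at $q$.

Make a base change so that the horizontal zeros of $\alpha$ are sections, and resolve the total space minimally. This multiplies all distances and multiplicities by the same factor, and afterwards the horizontal zeros avoid the nodes. At each node we then have
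\[
\alpha=s^{j}x^{k'}\cdot(\text{unit})\cdot dx/x,
\]
where $k'\geq1$ by the period argument above, for an orientation which now depends on $\alpha$. The leading form of $\alpha$ has a zero of order $k'-1$ on the lower branch and a pole of order $k'+1$ on the upper branch.

On a component other than $C_0$ the leading form is non-zero and has vanishing $a$-periods, so it has a pole. A tree has one edge fewer than it has vertices. Hence each such component carries exactly one pole, and this lies at the node leading to $C_0$. Now $k'=1$ at $q$, and a form on $\PP^1$ whose only pole is a double one has no zeros. By induction, $k'=1$ all along the path from $C_0$ to $C$, since the components on it after $C_0$ are rational. So $\alpha$ vanishes along $C$ to order exactly $h(C)$, and $d(C)\leq h(C)$.
\end{proof}

From now on $f$ carries the orientation of Lemma \ref{slopes}. For any component $C$ of a fibre, the lemma gives
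\begin{equation}\label{degrees}
Z\cdot C=l(C)-u(C),\qquad M\cdot C=2g(C)-2+2u(C).
\end{equation}

\begin{lemma}\label{split}
The line bundle $\omega$ is nef. Each connected component of $N$ maps isomorphically onto a Cartier divisor in $T$.
\end{lemma}

\begin{proof}
Let $C$ be a rational component with at most two nodes. Since $\phi$ is stable, $M\cdot C>0$. By \eqref{degrees}, $C$ has exactly two nodes and is the upper branch at both. In particular there are no rational tails. So $\omega$ is pulled back from the stable model, and it is nef.

As $N\to T$ is finite and unramified, it remains to show that it is injective on each connected component. A node cuts its fibre into a lower and an upper half, both of positive genus. The $3$-torsion of the Jacobian of the lower half is a subgroup of the constant group $\cJ[3]$, and it is locally constant along $N$. Suppose that two distinct nodes of one fibre give the same subgroup. Then the part of the fibre between them has genus zero, so it is a chain of rational curves. By the first paragraph this chain is a single curve, which is the upper branch at both nodes. The two lower halves are then disjoint, a contradiction.
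\end{proof}

We denote the connected components of $N$ by $N_e$, and regard them also as divisors in $T$. They may be reducible and non-reduced. Put $\mu_e=M|_{N_e}$.

\subsection{The contradiction}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda=c_1(E)$ and $n=[F:\Q]$. The class $\lambda$ is nef, and $\lambda^3>0$ because it is pulled back from an ample class on $\cA_g^*$ by a generically finite map.

Every line subbundle $L\subset E$ gives a non-zero map $f^*L\to M$. By Lemma \ref{hodge}, the class $M-H$ is therefore pseudo-effective, where $H=f^*\lambda/n$. Both $M$ and $H$ are nef, so
\[
M^4\geq M^3H\geq M^2H^2\geq MH^3=\frac{2g-2}{n^3}\,\lambda^3>0 .
\]
Theorem \ref{cubic} below now gives $\ch_3(E)<0$, contradicting Lemma \ref{hodge}.
\end{proof}

What is left is the following formula. Neither it nor Lemmas \ref{slopes} and \ref{split} make any use of endomorphisms.

\begin{theorem}\label{cubic}
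For $f:X\to T$ as in \S\ref{setup} one has
\begin{equation}\label{formula}
-720\ch_3(E)=M^4+4\,M^2\cdot\omega\cdot Z+4\sum_e\mu_e^2\cdot[N_e].
\end{equation}
In particular $-720\ch_3(E)\geq M^4$.
\end{theorem}

The inequality follows from \eqref{formula}, because $M$ and $\omega$ are nef and $Z$ is effective. To prove \eqref{formula} we distribute the difference of its two sides over the components of $Z$. These are families of rational curves over surfaces, and we treat such families first.

\subsection{Families of rational curves}

\begin{lemma}\label{rational}
Let $\pi:\Gamma\to W$ be an oriented nodal family of genus zero over a surface, with dualizing sheaf $K$ and scheme of nodes $S$. Assume that $\pi$ has a section $p$ in its smooth locus, and that each connected component of $S$ embeds in $W$. Let $V$ be a line bundle on $\Gamma$ of degree $l(C)-u(C)$ on every component $C$ of every fibre. Then
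\[
2K^2V-V^3+(\psi^--\psi^+-V)\cdot[S]=0 .
\]
\end{lemma}

\begin{proof}
A line bundle of degree zero on all components of all fibres is pulled back from $W$; we use this twice. For any line bundle $L$ on $\Gamma$, \eqref{grr} gives
\begin{equation}\label{ch2}
12\ch_2(R\pi_*L)=2L^3-3L^2K+L\cdot(K^2+[S]).
\end{equation}

Let $S_j$ be a connected component of $S$, and let $G_j\subset\Gamma$ be the upper half of $\pi^{-1}(S_j)$. It is a Cartier divisor, with equation $x$ near $S_j$. In a fibre over $S_j$ it has degree $1$ on the lower branch at the node, $-1$ on the upper branch, and $0$ on all other components. Therefore
\begin{equation}\label{Vsum}
V=\sum_jG_j+\pi^*w
\end{equation}
for a line bundle $w$ on $W$.

Write $\psi_j^\pm$ for the degree of $\psi^\pm$ on $[S_j]$, and $q\subset G_j$ for the section given by the node. Then $G_j|_{G_j}=\pi^*S_j-q$. The bundle $K|_{G_j}$ is trivial along $q$ and has degree $-1$ on the fibres of $G_j\to S_j$. Hence
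\[
S_j^2=-\psi_j^--\psi_j^+,\qquad G_j^3=2\psi_j^-+\psi_j^+,\qquad G_j^2K=\psi_j^-+\psi_j^+ .
\]
Since $\Gamma\to W$ and $G_j\to S_j$ have fibres of genus zero, $R\pi_*\cO(-G_j)=\cO(-S_j)$. So \eqref{ch2} yields
\[
G_j\cdot(K^2+[S])=-2G_j^3-3G_j^2K-6S_j^2=\psi_j^+-\psi_j^- .
\]
Also $\pi_*(K^2+[S])=12\,c_1(R\pi_*\cO)=0$. With \eqref{Vsum} this gives
\begin{equation}\label{first}
V\cdot(K^2+[S])=(\psi^+-\psi^-)\cdot[S].
\end{equation}

Next let $L=-p+\sum' G_j$, where the sum runs over those $j$ for which $p$ lies in the lower half over $S_j$. This bundle has degree $l(C)-1$ on each component $C$ of a fibre. A section of $L$ on a fibre which vanishes on all the upper neighbours of $C$ has $l(C)$ zeros on $C$, so it vanishes on $C$. By descending induction along the oriented tree, $L$ has no sections on any fibre. Its total degree is $-1$, so $R\pi_*L=0$.

The bundle $2L-K-V$ has degree zero on all components, so it is a pull-back. By \eqref{grr} and the projection formula, the right side of \eqref{ch2} therefore vanishes also when $L$ is replaced by $(K+V)/2$. Using $K\cdot[S]=0$, this says
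\begin{equation}\label{second}
V^3-K^2V+2\,V\cdot[S]=0 .
\end{equation}
The lemma is the difference of \eqref{first} and \eqref{second}.
\end{proof}

\subsection{The third Chern character}

\begin{proof}[Proof of Theorem \ref{cubic}]
The germs $a$ of Lemma \ref{slopes} glue to a divisor $a_e$ on an analytic neighbourhood of $N_e$ in $T$. Put $b_e=a_e+N_e$, so that near these nodes
\[
Z=\dv(x)+f^*a_e=-\dv(y)+f^*b_e .
\]
Since $\omega|_N$ is trivial we have $Z|_{N_e}=-\mu_e$. This gives, on $N_e$,
\begin{equation}\label{psi}
\psi^-=\mu_e+a_e,\qquad\psi^+=-\mu_e-b_e .
\end{equation}
Set
\[
Q_e(v)=v^2+3\mu_ev-\mu_e^2,\qquad
\theta_e=3\mu_e+a_e+b_e=\mu_e+\psi^--\psi^+ .
\]
Then \eqref{psi} gives
\[
(\psi^-)^2-\psi^-\psi^++(\psi^+)^2=4\mu_e^2+Q_e(b_e)+a_e\theta_e ,
\]
while $\omega=M+Z$ gives
\[
\omega^4=M^4+4M^2\omega Z+(2\omega^2Z-Z^3)Z .
\]
In view of \eqref{mumford}, we have to prove the vanishing of
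\begin{equation}\label{R}
R=(2\omega^2Z-Z^3)\cdot Z+\sum_e\big(Q_e(b_e)+a_e\theta_e\big)\cdot[N_e].
\end{equation}

\smallskip\noindent\emph{Step 1: the components of $Z$.}
Let $W$ be an irreducible component of $D$. By Lemma \ref{split}, the nodes of the general fibre over $W$ correspond to the $e$ with $W\subseteq N_e$, and they form disjoint sections over all of $W$. Cut $f^{-1}(W)$ along these sections. Since the branches are labelled, we obtain nodal families $\Gamma\to W$, one for each vertex of the general dual tree. As a cycle, $Z=\sum d_\Gamma\,\Gamma$, summed over all $W$ and $\Gamma$. If $d_\Gamma\neq0$, then $\Gamma\to W$ has genus zero by Lemma \ref{slopes}.

The cuts give disjoint sections $p_e$ in the smooth locus of $\Gamma\to W$. Let $I(\Gamma)$ be the set of indices $e$ which occur. For $e\in I(\Gamma)$ put
\[
(\epsilon_e,v_e)=
\begin{cases}
(+1,\ a_e|_W)&\text{if $\Gamma$ is the lower branch,}\\
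(-1,\ b_e|_W)&\text{if $\Gamma$ is the upper branch.}
\end{cases}
\]
Let $S_\Gamma$ be the scheme of nodes of $\Gamma\to W$. It consists of connected components of the schemes $N_e\cap W$ with $W\not\subseteq N_e$. It inherits an orientation, and a class $\theta$ from the $\theta_e$.

\smallskip\noindent\emph{Step 2: distributing $R$.}
We claim that $R=\sum d_\Gamma R_\Gamma$, where
\begin{equation}\label{RGamma}
R_\Gamma=(2\omega^2Z-Z^3)\cdot\Gamma-\sum_{e\in I(\Gamma)}\epsilon_e\,Q_e(v_e)\cdot[W]+\theta\cdot[S_\Gamma].
\end{equation}
For the first term of \eqref{R} this is clear. For the second, we use the commutativity of the intersection of Cartier divisors: we compute $a_e\cdot[N_e]\in H_2(N_e)$ by expanding $a_e$ into its irreducible components and intersecting each of them with $N_e$. There are two kinds of components.

Suppose first that $W\subseteq N_e$, and let $\Gamma^-$ and $\Gamma^+$ be the lower and the upper branch. The multiplicities of $a_e$, $b_e$ and $N_e$ along $W$ are $d_{\Gamma^-}$, $d_{\Gamma^+}$ and $d_{\Gamma^+}-d_{\Gamma^-}$. On $W$ we have
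\[
N_e\,\theta_e=(b_e-a_e)\,\theta_e=Q_e(b_e)-Q_e(a_e).
\]
So the contribution of $W$ to the $e$-th summand of \eqref{R} is the degree on $W$ of
\[
(d_{\Gamma^+}-d_{\Gamma^-})\,Q_e(b_e)+d_{\Gamma^-}\big(Q_e(b_e)-Q_e(a_e)\big)
=d_{\Gamma^+}Q_e(b_e)-d_{\Gamma^-}Q_e(a_e).
\]
These contributions add up to the middle terms of \eqref{RGamma}.

Suppose next that $W\not\subseteq N_e$. A connected component $S'$ of $N_e\cap W$ belongs to $S_\Gamma$ for exactly one $\Gamma$ over $W$. Near $S'$ the multiplicity of $a_e$ along $W$ is $d_\Gamma$, because $x$ does not vanish identically on $\Gamma$. So $S'$ contributes $d_\Gamma\,\theta_e\cdot[S']$. These contributions add up to the last terms of \eqref{RGamma}, and the claim follows.

\smallskip\noindent\emph{Step 3: $R_\Gamma=0$ when $d_\Gamma\neq0$.}
Let $K$ be the dualizing sheaf of $\Gamma\to W$, and let $\psi_e=K|_{p_e}=-p_e|_{p_e}$. With all sums taken over $I(\Gamma)$, write
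\[
\omega|_\Gamma=K+\sum p_e,\qquad Z|_\Gamma=V+\sum\epsilon_ep_e .
\]
By \eqref{degrees} and Lemma \ref{split}, the family $\Gamma\to W$ and the bundle $V$ satisfy the hypotheses of Lemma \ref{rational}; note that $I(\Gamma)$ is not empty.

From \eqref{psi} we get $\mu_e=\epsilon_e\psi_e-v_e$ on $W$, and hence $V|_{p_e}=v_e$. As $\omega$ is trivial along each $p_e$, we find
\begin{align*}
\omega^2Z\cdot\Gamma&=K^2V+\sum v_e\psi_e,\\
Z^3\cdot\Gamma&=V^3+\sum\big(3\epsilon_ev_e^2-3v_e\psi_e+\epsilon_e\psi_e^2\big),\\
\epsilon_eQ_e(v_e)&=-3\epsilon_ev_e^2+5v_e\psi_e-\epsilon_e\psi_e^2 .
\end{align*}
When these are substituted into \eqref{RGamma}, all the terms indexed by $I(\Gamma)$ cancel. On $S_\Gamma$ we have $M=-Z=-V$. Therefore
\[
R_\Gamma=2K^2V-V^3+(\psi^--\psi^+-V)\cdot[S_\Gamma],
\]
and this is zero by Lemma \ref{rational}.
\end{proof}

\section{Dihedral covers and sharpness}

\subsection{The extremal families}

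The following construction is taken from \cite{El}. For completeness we include a proof that it gives three moduli.

Let $p\geq7$ be a prime, and let $\widetilde C\to C$ be a connected \'etale cyclic cover of degree $p$ of a curve of genus two, with generating automorphism $\rho$. The hyperelliptic involution of $C$ lifts to an involution $\iota$ of $\widetilde C$ with $\iota\rho\iota=\rho^{-1}$. Put $C'=\widetilde C/\langle\iota\rangle$.

Each of the $p-1$ non-trivial eigenspaces of $\rho$ in $H^1(\widetilde C,\C)$ has dimension two. The involution $\iota$ exchanges them in pairs, and it acts by $-1$ on $H^1(C,\C)$. Hence $C'$ has genus $g=(p-1)/2$, and the Prym variety of $\widetilde C\to C$ is isogenous to $J(C')^2$. Moreover $\rho+\rho^{-1}$ gives real multiplication on $J(C')$ by $\Q(\zeta_p+\zeta_p^{-1})$.

\begin{lemma}\label{sharp}
The curves $C'$ form a three-dimensional subset of $\cM_g$.
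\end{lemma}

\begin{proof}
The covers $\widetilde C\to C$ have three moduli. So it is enough to show that the Prym variety is not isotrivial in any one-parameter family in which $C$ varies.

After a base change, complete such a family to an admissible cyclic cover of stable families over a smooth projective curve. Let $\lambda>0$ and $\widetilde\lambda$ be the degrees of the two Hodge bundles. The Hodge bundle of the Prym variety has degree $\widetilde\lambda-\lambda$.

A node of thickness $m$ downstairs is covered either by $p$ nodes of thickness $m$ or by one node of thickness $m/p$. Let $\delta'$ be the total thickness of the nodes of the second kind. These nodes are non-separating, because the cover is abelian. So the relation $10\lambda=\delta_0+2\delta_1$ in genus two \cite{Mu} gives $\delta'\leq10\lambda$. The dualizing sheaf upstairs is the pull-back of the one downstairs, and Noether's formula yields
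\[
\widetilde\lambda-\lambda=(p-1)\lambda-\frac{p^2-1}{12p}\,\delta'
\ \geq\ \frac{(p-1)(p-5)}{6p}\,\lambda>0 .\qedhere
\]
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The abelian varieties with multiplication by some field of degree $>g/2$ form a countable union of closed subvarieties of $\cA_g$. So one such field $F$ acts up to isogeny on the Jacobian at the geometric generic point of $Y$. For every $\sigma$ we have
\[
n_\sigma+n_{\bar\sigma}=\frac{2g}{[F:\Q]}<4 ,
\]
which implies \eqref{signature}. The Torelli map is injective, so Theorem \ref{main}, applied to the closure of the image of $Y$, gives $\dim Y\leq3$. The last assertion follows from Lemma \ref{sharp}.
\end{proof}

\begin{remark}
Both bounds in Theorem \ref{main} are also attained with $F$ a CM field. Let $P_d$ denote a general polynomial of degree $d$. The curves $y^3=P_6(x)$ have three moduli and multiplicities $3,1$. The curves $y^5=P_5(x)$ have two moduli and multiplicities $3,2,1,0$.

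Our proof needs $F$ to be a field in Lemma \ref{boundary}. For a product of fields the boundary $Y^*\setminus Y$ can have positive dimension, and the argument then gives only $\dim Y\leq3+\dim(Y^*\setminus Y)$.
\end{remark}

\end{document}
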